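\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{claim}{Claim}[thm]
\newcommand{\eps}{\varepsilon}
\newcommand{\ca}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title{Monochromatic cycle partitions of complete graphs:\\ close bounds on the leading constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s, Gy\'arf\'as and Pyber asked how many vertex-disjoint monochromatic cycles are needed to cover an $r$-edge-coloured complete graph. For large complete graphs, the best bounds in the literature are $(1-o(1))r\log\log r$ and $100r\log r$. We prove that, for large $r$, the answer lies between
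\[0.34\,r\log r\qquad\text{and}\qquad 0.48\,r\log r.\]
We also construct colourings in which every vertex sees at most $r$ colours and $0.59\,r\log r$ cycles are needed. Hence local colourings require asymptotically more cycles than ordinary ones.
\end{abstract}

\section{Introduction}

How few monochromatic cycles suffice to partition the vertices of an edge-coloured complete graph?\footnote{As usual, single vertices and single edges count as cycles. Logarithms are natural.} For two colours the answer is two, as conjectured by Lehel and proved by Bessy and Thomass\'e \cite{BT}. For $r$ colours, Erd\H{o}s, Gy\'arf\'as and Pyber \cite{EGP} showed that $\ca O(r^2\log r)$ cycles are enough, and conjectured that $r$ are. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi \cite{GRSS} improved the bound to $100r\log r$ for large complete graphs.

Pokrovskiy \cite{Pok} showed that $r+1$ cycles may be necessary, but a linear bound remained plausible. Di Braccio and Patel \cite{DP}, who solved the minimum degree version of the problem up to a factor of $\log r$, conjectured a linear bound even for $n$-vertex graphs of minimum degree $(1-e^{-r})n$. Li and Wang \cite{LW} ruled this out with colourings of complete graphs that need $(1-o(1))r\log\log r$ monochromatic paths. For balanced complete bipartite graphs they obtained $\Omega(r\log r)$.

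Write $cp(G)$ for the least number of monochromatic cycles partitioning an edge-coloured graph $G$, and put
\[cp_r:=\limsup_{n\to\infty}\ \max\{cp(G): G\text{ is an $r$-edge-coloured }K_n\}.\]

\begin{problem}\label{prob}
Determine the asymptotic behaviour of $cp_r$.
\end{problem}

Our main result does so up to a factor smaller than $1.42$. It does not identify the leading constant.

\begin{thm}\label{thm:main}
For all sufficiently large $r$,
\[0.34\,r\log r\le cp_r\le 0.48\,r\log r.\]
\end{thm}

Previous upper bounds are greedy. A longest monochromatic cycle covers about a $1/r$ fraction of the remaining vertices, and affine planes show that no more can be guaranteed. At this rate it takes $r\log r$ cycles just to reduce the leftover to $n/r$ vertices. Theorem~\ref{thm:main} covers the whole graph with fewer than half as many.

A colouring is \emph{$r$-local} if at most $r$ colours appear at each vertex. Define $lcp_r$ in the same way as $cp_r$, but over $r$-local colourings. Conlon and Stein \cite{CS} proved that $lcp_r=\ca O(r^2\log r)$, and S\'ark\"ozy \cite{Sar} that $lcp_r=\ca O(r\log r)$. These match the bounds for ordinary colourings, and $lcp_2=cp_2$ by \cite{CS}. Our second result, together with the first, shows that the two problems have different asymptotic answers.

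\begin{thm}\label{thm:local}
We have $lcp_r\ge (1-o(1))\dfrac{r\log r}{1+\log 2}$. In particular, $lcp_r\ge 0.59\,r\log r\ge 1.2\,cp_r$ for all sufficiently large $r$.
\end{thm}

Both lower bounds also hold for paths, even if $o(n)$ vertices may be left uncovered.

\subsection{Proof overview and organization}

As in \cite{LW}, the vertices in our constructions carry private random labels, and the obstruction is a failure of Hall's condition. The monochromatic components behave like independent random sets of density $\Theta(1/r)$, so $\Theta(r\log r)$ of them are needed to get the uncovered fraction down to about $1/r$. There is an unavoidable exception, because the $r$ components through any vertex $v$ cover everything. We arrange that a vertex $u$ covered by a bipartite component through $v$ has its neighbours in that component inside a set of density $r^{-1+o(1)}$ depending only on $v$.

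The difficulty is to achieve this at \emph{both} ends of an edge, without creating other efficient covers. Each vertex has an address with many coordinates. To decide the colour of an edge, each end reads a few coordinates of the other address, and uses them to decide which coordinates of its own address to hide. This circular rule is consistent because the coordinates hidden by one end can be chosen to avoid those read by the other. The patterns of reading and hiding are designed so that an efficient cover must keep the address at the far end almost constant. We prove this with the Loomis--Whitney inequality.

For the upper bound we use \L uczak's connected matching method \cite{Luc} and look for an almost perfect fractional matching in few components of a reduced graph. First we spend $\ca O(r)$ components to create spare capacity at half of the vertices. This plays the role of the half-dense matchings of \cite{GRSS} and the triangles and barbells of \cite{DP}, but on a much larger scale. It allows vertices that are already covered to serve as partners for others.

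We then choose components in batches. Components of the same colour are disjoint, so the largest components of a suitable colour cover at twice the greedy rate. If they do not do slightly better still, then the components are close to cliques, and those through a single vertex do better. A potential function ensures that enough partners are always available.

Section~\ref{sec:prelim} collects tools and Section~\ref{sec:lower} contains the constructions. Spare capacity is created in Section~\ref{sec:abs} and used in Section~\ref{sec:cover}. The theorems are deduced in Section~\ref{sec:main}, and Section~\ref{sec:end} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\deg_c(u,S)$ for the number of vertices of $S$ joined to $u$ in colour $c$. A \emph{monochromatic component} is a component of the graph formed by one colour. A \emph{connected matching} is a matching inside one monochromatic component.

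For a weighting $\omega$ of the edges, the \emph{load} of a vertex $x$ is $\omega(x):=\sum_y\omega(xy)$. A \emph{fractional matching} is a nonnegative weighting with all loads at most $1$. It \emph{saturates} the vertices of load $1$. It \emph{uses at most $s$ components} if its support lies in a union of $s$ monochromatic components.

We write $x_+:=\max\{x,0\}$, and $a\ll b$ means that $a$ is sufficiently small in terms of $b$. Unless stated otherwise, asymptotic notation refers to $r\to\infty$.

\subsection{Classical tools}

Besides the Chernoff--Hoeffding bounds and K\H{o}nig's theorem, we need the following.

\begin{thm}[Erd\H{o}s--Gallai \cite{EG}]\label{thm:EG}
A graph of average degree $d$ contains a path with at least $d$ edges.
\end{thm}

\begin{thm}[Loomis--Whitney \cite{LoW}]\label{thm:LoW}
If $A\subseteq[N]^d$ has density $\gamma$, where $d\ge2$, then in some coordinate direction $A$ meets at least a $\gamma^{1-1/d}$ fraction of the axis-parallel lines.
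\end{thm}

The \emph{triangle cycle} $T_h$ consists of a cycle $u_1\dots u_h$ and \emph{tips} $v_1,\dots,v_h$, where $v_i$ is adjacent to $u_i$ and $u_{i+1}$. It stays Hamiltonian when any set of tips is deleted.

\begin{lem}[\cite{EGP}; see {\cite[Lemma 2.6]{CS}}]\label{lem:tri}
The $r$-colour Ramsey number of $T_h$ is $\ca O(hr^{3r})$.
\end{lem}

\begin{lem}[{\cite[Lemma 4.1]{DP}} with $\delta=r^{-7r}$]\label{lem:DP}
Let $|B|$ be large in terms of $r$, and let $|A|\le |B|/r^{40r}$. In every $r$-edge-colouring of the complete bipartite graph between $A$ and $B$, the set $A$ can be covered by $\ca O(r)$ vertex-disjoint monochromatic cycles.
\end{lem}

\subsection{Regularity}

We use the connected matching method in the following standard form.

\begin{lem}\label{lem:reg}
Let $1/n\ll\eps,1/t_0,1/r$. For every $r$-edge-coloured $K_n$ there is an $r$-edge-coloured graph $G$ on $t\ge t_0$ vertices, with $\delta(G)\ge(1-\eps)t$, that has the following property. If $G$ has a fractional matching of total load $\ell$ using at most $s$ components, then $K_n$ has at most $s$ vertex-disjoint monochromatic cycles covering at least $(\ell/t-\eps)n$ vertices.
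\end{lem}

\begin{proof}
Apply the multicolour regularity lemma with a parameter $\eps'\ll\eps,1/t_0,1/r$, and discard the few clusters that lie in many irregular pairs. Let $G$ be the graph of pairs that are regular in all colours, each given its densest colour.

A maximum fractional matching can be taken half-integral. So after halving each cluster we obtain disjoint regular pairs of density at least $1/(2r)$, each belonging to one of the $s$ components, which cover at least $(\ell/t-\eps/2)n$ vertices. Now follow the usual procedure \cite{Luc,GRSS}. Make the pairs super-regular and pick an edge in each. Join the edges belonging to each component into a cycle, using disjoint paths of bounded length \cite[Lemma 2.5]{DP}. Finally, rebalance each pair and replace its edge by a spanning path of the pair \cite[Lemma 2.6]{DP}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Fix $p\in(0,1)$ and positive integers $B,H$. A \emph{signature} is a random $B\times H$ array of independent bits, each equal to $1$ with probability $p$. It \emph{accepts} a position if that position holds the first $1$ of its row. (This is the min-hash rule of Broder \cite{Bro}.) Two signatures \emph{agree} if they accept a common position. Let $q>0$ be the probability that two independent signatures do not agree, and let $\lambda:=-\log(1-p)$. Note that
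\begin{equation}\label{eq:sig}
\PP(\text{none of $j$ given positions is accepted})\ge \max\{e^{-\lambda j},e^{-\lambda BH}\}.
\end{equation}
We treat two cases together. In the \emph{ordinary case} put $R:=B\lambda+4q$. In the \emph{local case} assume $H=1$ and put $R:=Bp\lambda+2q$.

\begin{prop}\label{prop:lower}
Fix $\eps\in(0,1/100)$. Let $r$ be sufficiently large, and let $n$ be large in terms of $r$. There is a colouring of $K_n$ in which any $(1-20\eps)r\log r/R$ or fewer vertex-disjoint monochromatic paths miss $\Omega_r(n)$ vertices. It has at most $r$ colours in the ordinary case, and is $r$-local in the local case.
\end{prop}

Fix a prime $k\ge1/\eps$, and let $n_0$ be the power of $k$ in $[\log^2r,k\log^2r)$. Put
\[t:=\lfloor(\log r)^{1/(50k)}\rfloor,\qquad L:=2t^2,\qquad m:=L^{4k},\qquad \delta:=e^{-\sqrt t}.\]
Let $N$ be the largest integer with $N\equiv1\pmod{k!}$ and $N^m\le k\lambda r/((1+10\eps)Rn_0)$, and set $\sigma:=k\lambda N^{-m}/2$. Since $m^6=o(\log r)$, we have
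\begin{equation}\label{eq:par}
N^m=r^{1-o(1)},\qquad \log N\ge m^5,\qquad (1-o(1))\frac r{1+10\eps}\le\frac{Rn_0}{2\sigma}\le\frac{r}{1+10\eps}.
\end{equation}
A quantity is \emph{negligible} if it is $\ca O(\log^{-C}r)$ for every $C$. For example, $t\delta^{c}$ is negligible for each fixed $c>0$.

\subsection{Reading and hiding coordinates}

Let $\Omega$ be a grid with $L^k$ rows and $L^{3k}$ columns. Its $m$ elements are called \emph{coordinates}. For $i\in[k]$, a \emph{basic reading set} of kind $i$ is a uniformly random subgrid with $L^{k-i}$ rows and $L^{k+i}$ columns. A \emph{basic hiding set} of kind $i$ is a uniformly random subgrid with $L^{i}$ rows and $L^{2k-i}$ columns. A \emph{reading set} or \emph{hiding set} of kind $i$ is the union of $t$ independent basic ones. It has at most $t\sqrt m\le\eps m$ elements.

Sets of different kinds tend to be disjoint. For sets of the same kind, no relabelling of the coordinates achieves this, even partially.

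\begin{lem}\label{lem:grid}
Let $J$ be a reading set of kind $i$, and $D$ an independent hiding set of kind $j$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $i\ne j$, then $\PP(J\cap D\neq\emptyset\mid J)\le1/2$.
\item If $i=j$ and $M\subseteq\Omega\times\Omega$ is a bipartite matching of size at least $\eps m$, then $D\times J$ contains no pair of $M$ with probability at most $e^{-\eps t/6}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix a basic reading set and take a random basic hiding set. If $i>j$, the expected number of common rows is $L^{j-i}$. If $i<j$, the expected number of common columns is $L^{i-j}$. So they meet with probability at most $1/L$, and $t^2/L=1/2$.

(ii) Let $J_0,D_0$ be independent basic sets and let $Z:=|M\cap(D_0\times J_0)|$. Then $\EE Z=|M|/m\ge\eps$. Two distinct coordinates both lie in $D_0$ with probability at most $f/m$, where $f=L^{k-i}$ if they share a row, $f=L^{k+i}$ if they share a column, and $f=1$ otherwise. For $J_0$ the corresponding factors $f'$ are $L^i$, $L^{2k-i}$ and $1$.

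Fix a pair of $M$. At most $2L^k$ other pairs share a column with it in their first or second entry, and for these $ff'\le L^{3k}$. Of the rest, at most $2L^{3k}$ share a row, and for these $ff'\le L^k$. All others have $ff'=1$. Hence $\EE Z^2\le\EE Z+|M|\cdot5m/m^2=6\EE Z$, and so $\PP(Z>0)\ge\eps/6$. Apply this to $t$ independent pairs of basic sets.
\end{proof}

\subsection{Cliques and rectangles}

We first colour a complete $k$-partite \emph{gadget}. Its parts $V_1,\dots,V_k$ are finite probability spaces, with measure denoted by $\mu$.

A \emph{type} of kind $i$ consists of a signature and a list of $t$ hiding sets of kind $i$, all independent. There are at most $2^{m^2}$ types. Each possible type, and each possible reading set, has probability at least $2^{-m^2}$. A random vertex of $V_i$ has a \emph{core} $(a,J,\varphi)$, consisting of
\begin{itemize}
\item a uniformly random \emph{address} $a\in\Z_N^\Omega$;
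\item an independent reading set $J$ of kind $i$;
\item a function $\varphi$ on $\Z_N^J$ whose values are independent types of kind $i$.
\end{itemize}
Hashing through a random set of coordinates is familiar from locality-sensitive hashing \cite{IM}. Further random choices will be added to the core in Lemma~\ref{lem:colour}.

Let $u\in V_i$ and $v\in V_j$, with $i\ne j$, have cores $(a,J,\varphi)$ and $(b,J',\varphi')$. Their \emph{slope} is $y:=(b-a)/(j-i)$. Their types towards each other are $\tau:=\varphi(y|_J)$ and $\tau':=\varphi'(y|_{J'})$.

For $x,y\in\Z_N^\Omega$ and a position $e$, the \emph{clique} $K(x,y,e)$ consists of the vertices of each $V_i$ for which $a=x+iy$ and the signature of $\varphi(y|_J)$ accepts $e$. If the signatures of $\tau$ and $\tau'$ agree, then $u$ and $v$ lie in a common clique.

Suppose they do not agree. Let $h(J,\tau')$ be the index of the first hiding set of $\tau'$ that is disjoint from $J$, or $\infty$ if there is none. Given $i$ and $\tau'$, call an index \emph{usual} if it is finite and $h(J,\tau')$ takes this value with probability at least $\delta$, for a random $J$ of kind $i$. By Lemma~\ref{lem:grid}(i), for independent random $J$ and $\tau'$,
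\begin{equation}\label{eq:usual}
\PP(h(J,\tau')\text{ is not usual})\le2^{-t}+t\delta.
\end{equation}
The pair $uv$ is \emph{regular} if both $h':=h(J,\tau')$ and $h:=h(J',\tau)$ are usual, and \emph{exceptional} otherwise.

For a regular pair, let $D$ be the $h$th hiding set of $\tau$ and $D'$ the $h'$th hiding set of $\tau'$. Record $\tau,\tau',h,h'$, together with $a^0$ and $b^0$, which are obtained by setting $a$ to zero on $D$ and $b$ to zero on $D'$. As $J\cap D'=\emptyset$, the vector $y|_J$ can be computed from $a$ and $b^0$. Similarly $y|_{J'}$ can be computed from $a^0$ and $b$. So the pairs with a given record form a \emph{rectangle} $X\times Y\subseteq V_i\times V_j$, where $X$ is defined by
\[a=a^0\text{ outside }D,\qquad h(J,\tau')=h',\qquad \varphi\Big(\tfrac{b^0-a}{j-i}\Big|_J\Big)=\tau,\]
and $Y$ is defined symmetrically. In particular,
\begin{equation}\label{eq:muX}
\mu(X)\ge\delta\,\PP(\tau)N^{|D|-m}.
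\end{equation}
For an exceptional pair, record $J,J',\tau,\tau'$ and the restrictions of $a$ and $b$ to $J\cup J'$. Again the pairs with a given record form a rectangle. Every side of a rectangle of either sort has measure between $N^{1/2-m}$ and $1/N$.

The \emph{scale} of a rectangle is $\sigma$ if it is regular and $\delta^{1/2}\sigma$ if it is exceptional. A reading set $J$ of kind $i$ is \emph{good} if, for each $j\ne i$ and a random type $\tau'$ of kind $j$, the index $h(J,\tau')$ is usual with probability at least $1-\delta^{3/4}$. By \eqref{eq:usual} and Markov's inequality, the probability that $J$ is not good is negligible.

\subsection{Colouring the gadget}

We now cut the rectangles into complete bipartite graphs, called \emph{bipartite pieces}. A \emph{piece} is a clique or a bipartite piece. When a part $V_i$ is fixed, a bipartite piece $P$ inherits from its rectangle a scale $\sigma_P$, and we write $X_P$ for the side of that rectangle in $V_i$.

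\begin{lem}\label{lem:colour}
We can add random choices to the cores, define the bipartite pieces, delete some vertices and colour the gadget so that the following hold.
\begin{enumerate}[label=\textnormal{(G\arabic*)}]
\item Every monochromatic component with an edge is a subgraph of a piece.
\item At most $(1+5\eps)kR/(2\sigma)$ colours appear in total (ordinary case) or at each vertex (local case).
\item In each part, the deleted vertices with a good reading set have measure at most $r^{-3}$.
\item Let $\ca S$ be a family of bipartite pieces. Before deletion, a random vertex of $V_i$ with a given core lies in no member of $\ca S$ with probability at least
\[\prod_{\ca R}\Big(1-\sum_{P\in\ca S,\ P\subseteq\ca R}\frac{\sigma_P}{\mu(X_P)}\Big)_+,\]
where $\ca R$ ranges over the rectangles whose side in $V_i$ contains that core.
\end{enumerate}
\end{lem}

\begin{proof}
Colour the clique $K(x,y,e)$ by the pair consisting of $y$ and the row of $e$. An edge in several cliques takes any one of their colours. Cliques of the same colour are vertex-disjoint, and the number of these colours is $BN^m=kB\lambda/(2\sigma)$.

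The \emph{demand} of $u\in V_i$ towards $V_j$ is the sum of $\mu(Y)/s$ over the rectangles $X\times Y\subseteq V_i\times V_j$ with $u\in X$, where $s$ is the scale. Fix $a$ and a good $J$. The measure of the set of $v\in V_j$ for which the signatures do not agree is an average of $N^{|J|}\ge N$ independent bounded variables with mean $q$, one for each value of $\varphi$. The measure of the set of $v$ for which $h(J',\tau)$ is not usual is a similar average, with mean bounded by \eqref{eq:usual}. So by Hoeffding's inequality, with probability at least $1-r^{-5}$ all demands of $u$ are at most
\[\frac{q+\delta}\sigma+\frac{2\delta^{3/4}}{\delta^{1/2}\sigma}\le\Delta:=\frac{(1+\eps)q}\sigma.\]
In the local case, with the same probability, $u$ lies in at most $(1+\eps)BpN^m$ cliques. Delete all vertices that violate these bounds.

\emph{Local case.} Split each side $X$ of a rectangle of scale $s$ into $\lceil\mu(X)/s\rceil$ \emph{strips}, by letting each vertex choose a strip uniformly and independently. Each pair of strips from opposite sides is a piece with its own colour. A vertex sees at most $(1+o(1))(k-1)\Delta$ such colours, which gives (G2). The other properties are immediate.

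\emph{Ordinary case.} For each $i<j$ we colour the rectangles between $V_i$ and $V_j$ with at most $2(1+3\eps)\Delta$ colours. Pairs $\{i,j\}$ with the same sum modulo $k$ are disjoint, so they may share their colours. This gives (G2).

Let $\ell:=\lceil\log^2r\rceil$, and take $\lceil2(1+\eps)\Delta/(k(k+1)\ell^2)\rceil$ \emph{palettes}, each with $(k+1)\ell$ \emph{slots}. Give each rectangle an independent \emph{rank}, equal to $\rho\in[k]$ with probability $2\rho/(k(k+1))$. Each side $X$ of a rectangle of rank $\rho$ and scale $s$ has $\lceil\mu(X)/(\rho\ell s)\rceil$ strips. A pair of opposite strips is a \emph{cell}. Give each cell an independent, uniformly random palette.

For each other part separately, a vertex processes its rectangles in decreasing order of rank. In each rectangle it chooses a uniformly random strip. Then, for each cell containing that strip, it chooses a uniformly random slot of the cell's palette among those it has not yet used. If it has already handled $\ell$ cells of this rank and palette, it skips the cell instead. Vertices that skip a cell are deleted.

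Colour an edge of a cell by the triple consisting of the palette, the slot of its end in $V_i$ and the slot of its end in $V_j$. There are at most $2(1+3\eps)\Delta$ triples. A piece is given by a cell and two slots. No vertex uses a slot twice, so pieces of the same colour are vertex-disjoint, and (G1) holds.

When a cell of rank $\rho$ is handled, at least $\rho\ell$ slots are free. So, whatever its choices in earlier rectangles, a vertex enters a given piece $P$ of the current rectangle with probability at most $\frac{\rho\ell\sigma_P}{\mu(X_P)}\cdot\frac1{\rho\ell}$. This proves (G4).

Finally, fix a core with demand at most $\Delta$. Its number of cells of rank $\rho$ is a sum of independent terms, each at most $N^{-1/2}\Delta/\ell$, with mean at most $(2+o(1))\Delta/(k(k+1)\ell)$. By Chernoff's bound, it obeys an upper bound of the same form except with probability $r^{-\omega(1)}$. Given this and the strips chosen, the number of these cells in a fixed palette is binomial with mean at most $(1+o(1))\ell/(1+\eps)$. It exceeds $\ell$ with probability $r^{-\omega(1)}$. By a union bound and averaging, the ranks and palettes can be fixed so that (G3) holds.
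\end{proof}

\subsection{Few pieces cover inefficiently}

The following lemma is the heart of the construction.

\begin{lem}\label{lem:hard}
Let $\ca S$ be a family of $\ca O(r\log r)$ pieces, and let $i\in[k]$. Suppose $\ca S$ has $n_1$ cliques and $n_2$ bipartite pieces with a side in $V_i$, and put $w:=\lambda N^{-m}n_1+\sigma n_2$. Before deletion, there are sets $I\subseteq V_i$ and $Z_j\subseteq V_j$ for $j\ne i$ such that:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item all vertices of $I$ have good reading sets, and $\mu(I)\ge(1-\zeta)e^{-(1+o(1))w}$ with $\zeta$ negligible;
\item $\mu(Z_j)\le r^{-1+5\eps}$ for each $j\neq i$;
\item every piece of $\ca S$ meeting $I$ is bipartite and has its other side in some $Z_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $w=\ca O(\log^3r)$. For a bipartite piece $P$, membership of $X_P$ consists of a condition on $(a,J)$ and one equation $\varphi(z_P)=\tau_P$, where $z_P$ depends on $(a,J)$. Let $g_P=g_P(a,J)$ equal $\PP(\tau_P)\sigma_P/\mu(X_P)$ if the condition on $(a,J)$ holds, and $0$ otherwise. Then $\EE g_P=\sigma_P$. For a family $\ca T$ of bipartite pieces and $z\in\Z_N^J$, put
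\[G_{\ca T}(z):=\sum_\tau\min\Big\{\PP(\tau),\sum_{P\in\ca T:\ z_P=z,\ \tau_P=\tau}g_P\Big\}.\]
We will set aside some pieces so that, for the remaining family, all these numbers are typically small.

Fix $j\ne i$, and let $\ca P$ consist of the pieces of $\ca S$ in regular rectangles between $V_i$ and $V_j$. Write $D_P,a_P,b_P$ for the data $D,a^0,b^0$ of the rectangle of $P$. Say that $P$ \emph{sees} $a$ if $a=a_P$ outside $D_P$. Give $P$ the \emph{mass} $\theta_P:=\sigma N^{m-|D_P|}$, and let $\Theta(a)$ be the total mass of the pieces of $\ca P$ that see $a$. Then $\EE\Theta\le w$, and $g_P\le\theta_P/\delta$ by \eqref{eq:muX}.

For coordinates $\alpha,\beta$, let $\ca L_{\alpha\beta}(a)$ be the set of $c\in\Z_N$ such that the pieces $P\in\ca P$ which see $a$ and satisfy $\alpha\in D_P$ and $b_P(\beta)=c$ have total mass at least $2^{-2m^2}$. This set does not depend on $a(\alpha)$, and it has at most $2^{2m^2}\Theta(a)$ elements.

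Call a pair of addresses $(a,b)$ \emph{rigid} if $\Theta(a)\le2^{m^2}$ and there are $S,S'\subseteq\Omega$, each of size at most $\eps m$, such that
\begin{equation}\label{eq:rigid}
b(\beta)\in\ca L_{\alpha\beta}(a)\qquad\text{for all }\alpha\notin S,\ \beta\notin S'.
\end{equation}

\begin{claim}\label{cl:heavy}
There is a set $\ca H$ of at most $N^{3\eps m}$ addresses such that, for all but a negligible fraction of addresses $a$, every $b$ for which $(a,b)$ is rigid lies in $\ca H$.
\end{claim}

\begin{proof}[Proof of claim]
Fix $S$, $S'$ and $a|_S$, and work in the resulting subcube of addresses. For $c\in\Z_N^{\Omega\setminus S'}$, let $A_c$ be the set of $a$ with $\Theta(a)\le2^{m^2}$ that satisfy \eqref{eq:rigid} with $c$ in place of $b$. Let $\gamma_c$ be its density in the subcube.

The sets $\ca L_{\alpha\beta}$ are constant along a line in direction $\alpha\notin S$. So such a line meets at most $2^{3m^3}$ of the sets $A_c$. Summing over directions, Theorem~\ref{thm:LoW} gives
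\[\sum_c\gamma_c^{1-1/m}\le m2^{3m^3}.\]
Thus the sets with $\gamma_c\le1/N$ have total density at most $m2^{3m^3}N^{-1/m}$. By \eqref{eq:par}, this is negligible even after summing over the at most $4^m$ choices of $S,S'$.

At most $m2^{3m^3}N$ vectors $c$ have $\gamma_c>1/N$. Put all their extensions into $\ca H$, for every choice of $S,S'$ and $a|_S$. Then $|\ca H|\le4^mN^{2\eps m}\cdot m2^{3m^3}N\le N^{3\eps m}$.
\end{proof}

Call $P\in\ca P$ \emph{heavy} if $b_P\in\ca H$, and let $\ca T_j$ consist of the other pieces of $\ca P$. Let $Z_j$ be the set of vertices of $V_j$ whose address differs from some member of $\ca H$ in at most $\eps m$ coordinates. Every heavy piece has a side in $Z_j$, and $\mu(Z_j)\le2^mN^{(4\eps-1)m}\le r^{-1+5\eps}$.

\begin{claim}\label{cl:light}
With all but negligible probability over $(a,J)$, we have $G_{\ca T_j}(z)\le\delta$ for every $z$.
\end{claim}

\begin{proof}[Proof of claim]
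Given $(a,J)$, call $P\in\ca P$ \emph{popular} if $G_{\ca P}(z_P)>\delta$, where $z_P=\frac{b_P-a}{j-i}|_J$. Suppose $P$ is popular. In the definition of $G_{\ca P}(z_P)$, the types whose inner sum is less than $2^{-m^2}\delta/2$ contribute at most $\delta/2$. So the other types have total probability at least $\delta/2$.

Each of these types has a hiding set $D$ such that the pieces $P'$ which see $a$ and satisfy $D_{P'}=D$ and $b_{P'}|_J=b_P|_J$ have total mass at least $2^{-m^2}\delta^2/(2t)\ge2^{-2m^2}$. For this $D$,
\begin{equation}\label{eq:DJ}
b_P(\beta)\in\ca L_{\alpha\beta}(a)\qquad\text{for all }(\alpha,\beta)\in D\times J.
\end{equation}
A type has $t$ hiding sets. Hence, if $P$ is popular, a random hiding set of kind $i$ satisfies \eqref{eq:DJ} with probability at least $\delta/(2t)$.

Discard the negligible fraction of addresses $a$ that have $\Theta(a)>2^{m^2}$ or are excluded in Claim~\ref{cl:heavy}. Fix a remaining $a$ and $P\in\ca T_j$. Then $(a,b_P)$ is not rigid. By K\H{o}nig's theorem, the pairs $(\alpha,\beta)$ with $b_P(\beta)\notin\ca L_{\alpha\beta}(a)$ contain a matching of size at least $\eps m$. By Lemma~\ref{lem:grid}(ii), random $D$ and $J$ satisfy \eqref{eq:DJ} with probability at most $e^{-\eps t/6}$. Therefore
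\[\PP_J(P\text{ is popular})\le 2te^{-\eps t/6}/\delta\le\delta^4.\]
On the remaining addresses, the sum of $g_P$ over the popular $P\in\ca T_j$ thus has expectation at most $\delta^3\,\EE\Theta\le\delta^3w$. It is at most $\delta$ with all but negligible probability, and then the claim holds for every $z$.
\end{proof}

Let $\ca T$ consist of all the $\ca T_j$, together with the pieces of $\ca S$ in exceptional rectangles with a side in $V_i$. The sum of $g_P$ over the latter has expectation at most $\delta^{1/2}w$. Let $n(a)$ be the number of cliques $K(x,y,e)\in\ca S$ with $x+iy=a$, so that $\EE n(a)=N^{-m}n_1$. By Claim~\ref{cl:light} and Markov's inequality, with all but negligible probability $(a,J)$ satisfies
\begin{equation}\label{eq:typ}
J\text{ is good},\qquad n(a)\le\delta^{-1/8},\qquad G_{\ca T}(z)\le2\delta^{1/4}\text{ for all }z.
\end{equation}
Let $I$ be the set of vertices that satisfy \eqref{eq:typ} and lie in no clique of $\ca S$ and no piece of $\ca T$. Only the bound on $\mu(I)$ remains to be proved.

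Fix $(a,J)$ satisfying \eqref{eq:typ}. Let $n_z$ count those of the $n(a)$ cliques that have $y|_J=z$, and let $\kappa_z$ be the probability that $\varphi(z)$ accepts none of their positions. The values of $\varphi$ are independent, and $\prod(1-x_l)_+\ge1-\min\{1,\sum x_l\}$. So (G4) gives
\[\PP(u\in I\mid a,J)\ge\prod_z\big(\kappa_z-G_{\ca T}(z)\big).\]
If $n_z=0$, the factor is at least $e^{-(1+o(1))G_{\ca T}(z)}$. Each of the at most $\delta^{-1/8}$ other factors is at least $(1-\ca O(\delta^{1/4}))e^{-\lambda n_z}$, by \eqref{eq:sig}. The product is therefore at least
\[(1-\ca O(\delta^{1/8}))\exp\Big(-(1+o(1))\Big(\lambda n(a)+\sum_{P\in\ca T}g_P\Big)\Big).\]
The quantity $\lambda n(a)+\sum g_P$ has expectation at most $w$. Jensen's inequality, conditional on \eqref{eq:typ}, now gives (i).
\end{proof}

\subsection{From the gadget to a complete graph}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
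Take $n_0$ \emph{blocks}, indexed by the points of an affine space over $\mathbb F_k$. Place a copy of the gadget on each line, with one part for each of its points. Parallel lines use the same colours, and different directions use disjoint sets of colours. Choose a prime $Q$ with $\eps r/3\le Q\le\eps r-1$.

Each block is a probability space. A random vertex of a block consists of independent vertices of the corresponding parts of the gadgets through it, and an independent uniform point of $\mathbb F_Q^2$. It is deleted if any of its gadget vertices is.

An edge between two blocks is coloured by the gadget on the line joining them. Inside the blocks we use $Q+1$ new colours, one for each direction of $\mathbb F_Q^2$. An edge receives the direction of a line through the points of its ends. We count the lines of $\mathbb F_Q^2$ in each block as further pieces, so (G1) holds for the whole colouring. By (G2) and \eqref{eq:par}, the number of colours in total, or at each vertex, is at most
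\[\frac{n_0-1}{k-1}\cdot\frac{(1+5\eps)kR}{2\sigma}+\eps r\le\frac{1+8\eps}{1+10\eps}r+\eps r\le r.\]
To obtain $K_n$, replace each surviving vertex by a number of copies proportional to its measure, up to rounding.

Consider $T\le(1-20\eps)r\log r/R$ disjoint monochromatic paths. For each path with an edge, choose a piece containing it. Define the \emph{weight} of a block as the sum of the numbers $w$ of Lemma~\ref{lem:hard} over the gadgets through it. Since $k\lambda N^{-m}=2\sigma$, the weights sum to at most $2\sigma T$. Only $\ca O(\log r)=o(n_0)$ blocks contain more than $Q/2$ chosen lines of $\mathbb F_Q^2$. By \eqref{eq:par}, one of the other blocks has weight at most
\[(1+o(1))2\sigma T/n_0\le(1-9\eps)\log r.\]
Let $I$ be the set of surviving vertices of this block that avoid its chosen lines and, in each gadget, belong to the set given by Lemma~\ref{lem:hard}. By independence and (G3), $I$ has measure at least $r^{-1+8\eps}$.

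In the chosen pieces, all neighbours of $I$ lie in a set $Z$ outside the block, of total measure at most $n_0r^{-1+5\eps}=o(r^{-1+8\eps})$. Each path contains at most one more vertex of $I$ than of $Z$. So the paths miss $\Omega_r(n)$ vertices.
\end{proof}

\section{Absorption}\label{sec:abs}

We turn to the upper bound. The next lemma finds a fractional matching whose loads can be lowered independently at half of the vertices.

\begin{lem}\label{lem:flex}
There is an absolute constant $\kappa>0$ such that the following holds for $1/n\ll1/r$. Let $G$ be an $r$-edge-coloured graph on $n$ vertices with $\delta(G)\ge(1-\kappa)n$. Then $G$ has a fractional matching $\omega$ using $\ca O(r)$ components, and a set $Q$ of at least $n/2$ vertices, with this property. For every $\xi:V(G)\to[0,\kappa]$ vanishing outside $Q$, some fractional matching $\omega'$ within the support of $\omega$ has loads $\omega'(x)=\omega(x)-\xi(x)$.
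\end{lem}

\begin{proof}
Let $\alpha:=10^{-7}$ and $\kappa:=\alpha^2/10$. For $f:V(G)\to\mathbb R$ put
\[E_\omega(f):=\sum_{xy\in E(G)}\omega(xy)|f(x)+f(y)|.\]
This is the quantity underlying Trevisan's bipartiteness ratio \cite{Tre}. A \emph{pattern} is a function with values in $\{0,\pm1\}$. It is \emph{wide} if its support has size at least $n/2$. In three steps we find $\omega$ with $E_\omega(f)>\kappa n$ for all wide patterns $f$.

\emph{Step 1: a spread fractional matching.} Let $d:=\lfloor\alpha n/(4r)\rfloor$. We greedily give all but $\alpha n$ vertices $x$ a set $N_x$ of $d$ neighbours. At any time, at most $\alpha n/3$ vertices lie in $3d/\alpha$ or more of these sets. So while $\alpha n$ vertices are unserved, at least $2\alpha n/3$ unserved vertices lie in fewer sets. Among them, some colour has average degree at least $\alpha n/(2r)$, and hence has a connected subgraph of minimum degree at least $d$. Serve $d$ vertices inside this subgraph.

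The process takes $\ca O(r)$ rounds, and each vertex ends up in at most $4d/\alpha$ sets. Adding weight $\alpha/(5d)$ to $xy$ whenever $y\in N_x$ gives a fractional matching $\omega_1$ using $\ca O(r)$ components.

\emph{Step 2: few patterns matter.} Call a pattern $f$ \emph{quiet} if $E_{\omega_1}(f)\le\alpha^2n/5$. Then at most $\alpha nd$ pairs $(x,y)$ with $y\in N_x$ have $f(y)\ne-f(x)$.

Sample a sequence of $h:=\lceil n/(\alpha d)\rceil=\ca O(r)$ independent uniform vertices. Guess that $f(x)=-f(y)$, where $y$ is the first sampled vertex in $N_x$, and guess $0$ if there is no such $y$. For quiet $f$ the expected number of errors is at most $3\alpha n$. So with probability at least $1/2$ there are at most $6\alpha n$ errors.

Let $\ca F$ be a maximal family of wide quiet patterns that pairwise differ in more than $12\alpha n$ places. Some sample gives at most $6\alpha n$ errors for half of $\ca F$, and these patterns have distinct restrictions to the sample. Hence $|\ca F|\le2\cdot3^h$.

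\emph{Step 3: multiplicative weights.} Choose $T=\ca O(r)$ with $T\ge r$ and $|\ca F|e^{-T/80}\le2^{-T/80}$. For $f\in\ca F$, fix a set $S_f$ of at least $n/4$ vertices on which $f$ is a nonzero constant. We choose $T$ connected matchings in turn, each with $s:=\lfloor n/(500r)\rfloor$ edges. (If $\ca F$ is empty, skip this step and put $\omega_2=0$.)

Let $sx_f$ be the number of edges chosen so far inside $S_f$, counted with multiplicity. Pick $f\in\ca F$ with probability proportional to $2^{-x_f}$. Ignore the at most $n/250$ vertices already lying in $T/r$ or more matchings. Each $S_f$ still spans at least $n^2/40$ edges. So at least $n^2/80$ edges lie inside $S_f$ with probability at least $1/40$. By Theorem~\ref{thm:EG}, they contain a connected matching of size $s$, which we choose next.

As $2^{-y}\le1-y/2$ on $[0,1]$, each choice multiplies $\sum_f2^{-x_f}$ by at most $1-1/80$. So at the end $x_f\ge T/80$ for all $f\in\ca F$. Giving each matching weight $r/(2T)$ yields a fractional matching $\omega_2$ with $E_{\omega_2}(f)\ge sr/80\ge n/50000$ for all $f\in\ca F$.

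Changing a pattern at one vertex changes $E_{\omega_2}$ by at most $2$. By the maximality of $\ca F$, every wide quiet pattern has $E_{\omega_2}(f)\ge n/50000-24\alpha n\ge\alpha n$. Thus $\omega:=(\omega_1+\omega_2)/2$ satisfies $E_\omega(f)>\kappa n$ for all wide patterns.

\emph{Step 4: choosing $Q$.} Let $g$ be a pattern maximizing $\kappa|\operatorname{supp}g|-E_\omega(g)$. The maximum is nonnegative, so $g$ is not wide. Let $Q$ be its zero set.

For a pattern $f$, consider the patterns $g_\pm:=g\pm f\mathbf 1_Q$. Checking each edge shows that the average of $E_\omega(g_+)$ and $E_\omega(g_-)$ is at most $E_\omega(g)+E_\omega(f)$. By the choice of $g$,
\begin{equation}\label{eq:dual}
\kappa\sum_{x\in Q}|f(x)|\le E_\omega(f).
\end{equation}
This extends to real $f$ by integrating over the patterns $\operatorname{sign}(f)\mathbf 1_{|f|>\theta}$ for $\theta>0$.

The load vectors of the signed weightings $\zeta$ with $|\zeta|\le\omega$ on every edge form a compact convex set with support function $E_\omega$. By \eqref{eq:dual}, this set contains $\xi$. Take $\omega':=\omega-\zeta$ for a corresponding $\zeta$.
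\end{proof}

\section{Covering the reduced graph}\label{sec:cover}

Lemma~\ref{lem:flex} lets us assume that a positive fraction of the vertices are spare: they may be used, but need not be covered.

\begin{lem}\label{lem:cover}
Let $1/n\ll\eps\ll1/r\ll\gamma$. Let $G$ be an $r$-edge-coloured graph on $n$ vertices with $\delta(G)\ge(1-\eps)n$, and let $Q$ be a set of at least $\gamma n$ vertices. Then some fractional matching using at most $0.477\,r\log r$ components saturates all but at most $\eps n$ of the vertices outside $Q$.
\end{lem}

\begin{proof}
Put $\eta:=10^{-4}$, $C:=24/\eta$, $K:=4\log r$, $\lambda:=\log^2r$ and $\Lambda:=e^{\sqrt{\log r}}$. We maintain a set $I$ of waiting vertices, initially $V(G)\setminus Q$, and a set $F$, initially empty. Vertices leave $I$ in two ways.
\begin{itemize}
\item We may \emph{match} them, by removing the vertices of a matching inside $I$.
\item We may \emph{attach} a vertex $u$, by moving it to $F$ and giving it a probability distribution $\pi_u$ on neighbours that lie in $Q$ or are already in $F$.
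\end{itemize}
We ensure that the \emph{burden} $\sum_u\pi_u(x)$ of each vertex $x$ never exceeds $1$.

At the end, give the matched edges weight $1$. Then process the attached vertices in reverse order of attachment. When $u$ is reached, its load is at most its burden, and we raise it to $1$ by spreading the difference according to $\pi_u$. This gives a fractional matching saturating every vertex that has left $I$. It remains to choose the steps and count the components they use.

Write $m:=|I|$, and let $Q'$ be the set of vertices of $Q$ with no burden. While $m\ge n/r^2$, Theorem~\ref{thm:EG} gives a connected matching covering $m/(2r)$ vertices of $I$. Call its removal a \emph{greedy step}. We begin with $\ca O(r\log\Lambda)=o(r\log r)$ greedy steps, to reach $m\le n/\Lambda$. Until the very last step, each attached vertex will burden at most one vertex of $Q$, so $|Q'|\ge\gamma n/2$.

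The main phase lasts while $m\ge\Lambda n/r$. For $u\in I$, put $i_c(u):=\deg_c(u,I)$ and $d_c(u):=\deg_c(u,I\cup F)+n/r^2$, and define
\[b(u):=\frac1r\sum_{c}\frac{i_c(u)}{d_c(u)},\qquad \Phi:=\sum_{u\in I}(\lambda b(u))^C,\qquad\Psi:=m+\Phi.\]
Neither matching nor attaching increases any $b(u)$. So $\Phi$ never increases, and $\Psi$ drops by at least the number of vertices leaving $I$. Also $\Psi\le(1+\lambda^C)n/\Lambda\le n$.

An \emph{epoch} is a period during which $\lfloor\log_2m\rfloor$ is constant. The main phase has at most $K/2$ epochs. A vertex of $F$ is \emph{busy} if it has received burden at least $1/K$ in the current epoch. At most $Km$ vertices are busy. Each move below adds burden at most $1/K$ to a vertex of $F$, and none to a busy one. So burdens in $F$ stay at most $1$.

\begin{claim}\label{cl:move}
During the main phase there is always a move which, for some $1\le j\le r/\eta$, uses at most $j$ components and multiplies $\Psi$ by at most $e^{-2.1j/r}$.
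\end{claim}

\begin{proof}[Proof of claim]
Let $s:=\lceil3\Psi/r\rceil$. It suffices to reduce $\Psi$ by $3\Psi/r$ with one component, for instance by removing $s$ vertices from $I$.

\emph{Case 1: $\Phi\ge\eta\Psi$.} Attaching a set $A\subseteq I$ reduces $b(u)$ by
\[b_A(u):=\frac1r\sum_c\frac{\deg_c(u,A)}{d_c(u)}.\]
Let $I^+$ be the set of $u\in I$ with $(\lambda b(u))^C\ge\eta/2$. These vertices contribute at least $\eta\Psi/2$ to $\Phi$. If $|A|\le s$ and $u\in I^+$, then $b_A(u)\le rs/n=\ca O(\lambda^C/\Lambda)=o(b(u))$. So attaching such a set $A$ reduces $\Phi$ by at least
\[p(A):=\frac C2\sum_{u\in I^+}(\lambda b(u))^C\,\frac{b_A(u)}{b(u)}.\]
The function $p$ is additive in $A$, and $p(I)\ge C\eta\Psi/4=6\Psi$.

For each $u\in I$, all but $\eps n+rs\le|Q'|/2$ vertices $v\in Q'$ are joined to $u$ in a colour $c$ with $\deg_c(u,Q')\ge s$. By averaging, there are $v$, $c$ and a set $A$ of $c$-neighbours of $v$ with $p(A)\ge3\Psi/r$, such that $\deg_c(u,Q')\ge s$ for all $u\in A$. Attach $\min\{|A|,s\}$ vertices of $A$ to distinct $c$-neighbours in $Q'$. This uses one component and reduces $\Psi$ by at least $3\Psi/r$.

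\emph{Case 2: $\Phi<\eta\Psi$.} Now $m\ge(1-\eta)\Psi$ and $rs\le4m$. Since $\Phi\le m$, Jensen's inequality gives $\sum_{u\in I}b(u)\le m/\lambda$.

Call $u\in I$ \emph{rich} in colour $c$ if it has at least $Ks$ non-busy $c$-neighbours in $F$, and \emph{poor} in $c$ otherwise. For a monochromatic component $P$, let $A_P$ be the set of its vertices in $I$ that are rich in its colour. We attach such a vertex using the uniform distribution on its non-busy neighbours in $F$ in that colour. We may do this simultaneously for up to $s$ vertices in each of several components of one colour, since the components are disjoint and so no vertex receives more than $1/K$.

We may therefore assume that $|A_P|<s$ for all $P$. We may also assume that $I$ contains no monochromatic path with $s$ edges, as otherwise we could match $s$ vertices. So the edges inside $I$ can be oriented with all out-degrees at most $s$ in each colour.

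We first show that almost every edge inside $I$ has both ends rich in its colour. Charge an edge with exactly one poor end to that end, and an edge with two poor ends to its tail. If $u$ is poor in $c$, it is charged at most $\min\{i_c(u),2s\}$ edges of colour $c$. Over the colours in which $u$ is poor,
\[\sum d_c(u)\le m+Km+rKs+n/r\le10Km.\]
By Cauchy--Schwarz, the total charge of $u$ is at most
\[\Big(\sum\frac{2s\,i_c(u)}{d_c(u)}\Big)^{1/2}\Big(\sum d_c(u)\Big)^{1/2}\le m\sqrt{80Kb(u)}.\]
Summing over $u$, at most $m^2\sqrt{80K/\lambda}=o(m^2)$ edges have a poor end. As $\eps n=o(m)$, the graphs $P[A_P]$ have $(1-o(1))m^2/2$ edges in total.

Next we try the components of one colour. Let $a_1\ge a_2\ge\dots$ be their values of $|A_P|/\Psi$, padded with zeros, and let $\theta:=e^{-2.1/r}$. If $a_1+\dots+a_j\ge1-\theta^j$ for some $j\le r/\eta$, attach these $j$ sets and we are done. Otherwise, with $c_j:=(1-\theta)\theta^{j-1}$, summation by parts gives $\sum_{j\le r/\eta}a_j^2\le\sum_{j\le r/\eta}a_jc_j$. By Cauchy--Schwarz,
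\[\sum_{j\le r/\eta}a_j^2\le\sum_jc_j^2=\frac{1-\theta}{1+\theta}\le\frac{1.05}r.\]
The later terms contribute at most $\eta/r$, because $\sum a_j\le1$. If this happens for every colour, then $\sum_P|A_P|^2\le(1.05+\eta)\Psi^2\le1.051m^2$. Let $\bar e_P$ be the number of ordered pairs in $A_P\times A_P$, including the diagonal, that are not edges of $P$. It follows that
\begin{equation}\label{eq:nearclique}
\sum_P\bar e_P\le0.052m^2.
\end{equation}

Finally we try the components through one vertex. Suppose $v\in A_P$ has $d\ge1$ neighbours in $P[A_P]$, and that they span $\bar e$ of the pairs counted by $\bar e_P$. Pairing them up at random shows that some matching of $P$ inside this neighbourhood misses at most $\bar e/d$ of them. Since $\bar e\le\min\{\bar e_P,d^2\}$,
\[\frac{\bar e}d\le\frac{\bar e_P}{|A_P|}+|A_P|-d.\]
Over all $v\in A_P$, the right-hand side sums to $2\bar e_P$.

For a fixed $v$, these neighbourhoods in its at most $r$ components are disjoint. On average over $v\in I$, they contain all but $o(m)$ vertices of $I$. So by \eqref{eq:nearclique}, for some $v$ the matchings together miss at most $0.11m$ vertices of $I$. Removing them leaves potential at most $0.11m+\Phi\le e^{-2.1}\Psi$. This is a move with $j=r$.
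\end{proof}

Apply Claim~\ref{cl:move} until the main phase ends. Before the last move we have $\Psi\ge n/r$, so the phase uses at most $r\log r/2.1+r/\eta$ components. A further $o(r\log r)$ greedy steps give $m\le n/(\Lambda r)$.

To finish, write $c(uv)$ for the colour of $uv$. The sum
\[\sum_{u\in I\cap N(v)}\frac1{\deg_{c(uv)}(u,Q')}\]
has average at most $rm/|Q'|\le1$ over $v\in Q'$. Fix $v$ for which it is at most $1$. Attach every $u\in I\cap N(v)$ using the uniform distribution on its $c(uv)$-neighbours in $Q'$. All burdens are at most $1$, and only the components through $v$ are used. At most $\eps n$ vertices remain in $I$. In total we have used at most $(1/2.1+o(1))r\log r\le0.477\,r\log r$ components.
\end{proof}

\section{Proof of main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, apply the ordinary case of Proposition~\ref{prop:lower} with $B=1$ and $p=2\sqrt2-2$. As $H\to\infty$ we have $q\to1-p/(2-p)$, and hence
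\[R\to\log(3+2\sqrt2)+4-2\sqrt2=2.934\ldots<1/0.34.\]
Take $H$ large and $\eps$ small.

For the upper bound, let $1/n\ll1/t_0\ll\eps\ll1/r\ll\kappa$, where $\kappa$ is given by Lemma~\ref{lem:flex}. Consider an $r$-edge-coloured $K_n$. By Lemma~\ref{lem:tri}, we can set aside a monochromatic $T_h$ with $h=\Omega(nr^{-3r})$ and $h\le n/4$. Apply Lemma~\ref{lem:reg} to the other vertices to obtain a graph $G$ on $t$ vertices. Then apply Lemma~\ref{lem:flex} to $G$ to obtain $\omega$ and $Q$.

Let $N:=\lceil1/\eps\rceil$. Form a blow-up $G^*$ of $G$ in which each vertex $x$ has $\lfloor N(1-\omega(x))\rfloor$ ordinary copies, and each $x\in Q$ also has $\lfloor\kappa N\rfloor$ spare copies. Then $|G^*|\le2Nt$, and there are at least $\kappa Nt/3$ spare copies. So the spare copies form at least a $\kappa/6$ fraction of $G^*$, and $\delta(G^*)\ge(1-6\eps/\kappa)|G^*|$. By Lemma~\ref{lem:cover}, a fractional matching of $G^*$ using at most $0.477\,r\log r$ components saturates all but $12\eps Nt/\kappa$ ordinary copies.

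Project this fractional matching to $G$ and divide it by $N$. At each $x\in Q$, the spare copies contribute some load $\xi(x)\le\kappa$. Add the weighting $\omega'$ that Lemma~\ref{lem:flex} provides for $\xi$. The result is a fractional matching of $G$ with total load at least $(1-13\eps/\kappa)t$, using at most $0.477\,r\log r+\ca O(r)$ components.

By Lemma~\ref{lem:reg}, this many disjoint monochromatic cycles cover all but $14\eps n/\kappa\le h/r^{40r}$ of the vertices outside $T_h$. By Lemma~\ref{lem:DP}, the leftover can be covered by $\ca O(r)$ further cycles, whose other vertices are tips of $T_h$. One more cycle covers the rest of $T_h$. The total is at most $0.48\,r\log r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply the local case of Proposition~\ref{prop:lower} with $B=\lceil p^{-2}\log2\rceil$. As $p\to0$ we have $Bp\lambda\to\log2$ and $q=(1-p^2)^B\to1/2$. So $R\to1+\log2<1/0.59$. The comparison with $cp_r$ follows from Theorem~\ref{thm:main}.
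\end{proof}

\section{Concluding Remarks}\label{sec:end}

What remains of Problem~\ref{prob} is the value of the constant.

\begin{problem}
Do $cp_r/(r\log r)$ and $lcp_r/(r\log r)$ converge, and if so, to what?
\end{problem}

We do not expect either constant in Theorem~\ref{thm:main} to be sharp. The two proofs do, however, reflect the same trade-off. Cliques hold the most edges on a given number of vertices, but the cliques through one vertex give an efficient cover. Bipartite components can avoid this weakness, at the price of holding half as many edges. Our constructions mix the two kinds, and Claim~\ref{cl:move} uses only a crude form of the trade-off.

The upper bound relies on regularity, so $n$ must be very large in terms of $r$. It would be interesting to know whether $\frac12r\log r$ cycles suffice for every $n$ once $r$ is large.

\end{document}
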